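\documentclass{article}
\usepackage{amsmath,amsthm,amsfonts,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Fq}{{\mathbb F}_q}
\newcommand{\Fqb}{\overline{\mathbb F}_q}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\A}{{\mathbb A}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Gm}{{\mathbb G}_m}
\newcommand{\sE}{{\mathscr E}}
\newcommand{\sF}{{\mathscr F}}
\newcommand{\sG}{{\mathscr G}}
\newcommand{\sK}{{\mathscr K}}
\newcommand{\sL}{{\mathscr L}}
\newcommand{\sV}{{\mathscr V}}
\newcommand{\sW}{{\mathscr W}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Frob}{\mathrm{Frob}}

\begin{document}

\title{Horizontal Distribution of Exponential Sums\\ over Function Fields}
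\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study how an exponential sum defined over $\Fq[t]$, in any number
of variables, varies with the prime modulus. For fixed large $q$, we
obtain a power saving in the Weyl sum over primes attached to an
irreducible representation of the monodromy group, outside an explicit
degenerate class. The only ramification hypothesis is automatic in
large characteristic. This proves a function field form of Katz's
horizontal Sato-Tate conjecture for general exponential sums, one test
function at a time. As applications, we treat Deligne polynomials and
hypergeometric sums.

\medskip
\noindent{\bf Key words:} exponential sum, Fourier transformation,
nearby cycles, Sato-Tate conjecture.

\medskip
\noindent{\bf Mathematics Subject Classification:} 14F20, 11T23, 11T55.
\end{abstract}

\section*{Introduction}

A scheme $X$ over $\mathbb Z$ with a function $f$ gives an exponential
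sum $\sum_{x\in X(\mathbb F_p)}e^{2\pi if(x)/p}$ for each prime $p$.
Katz (\cite{K1}, \cite{K2}) asked how these sums vary with $p$.
Replacing $f$ by $\lambda f$ gives a sheaf on the $\lambda$-line which
is a Fourier transform. Its local monodromy is described by Laumon's
stationary phase principle \cite{L} and by the formulas of Fu
\cite{Fu}. By Deligne \cite{D2}, its global monodromy group governs the
distribution of the sums as $\lambda$ varies. The horizontal Sato-Tate
conjecture, stated in \cite{K1} for Kloosterman sums, predicts that the
same group governs the distribution when $\lambda=1$ and $p$ varies. It
is known for some sums whose monodromy is essentially abelian, such as
cubic Gauss sums \cite{HP} and Sali\'e sums \cite{DFI}. In this paper
we replace $\mathbb Z$ by $\Fq[t]$ and treat arbitrary $X$ and $f$.

\medskip
Fix a prime $\ell$ and an isomorphism $\Ql\cong\mathbb C$. Weights are
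taken with respect to this isomorphism. Let $q$ be a power of a prime
$p\ne\ell$, and let $\psi$ be a nontrivial additive character of
$\mathbb F_p$, extended to finite fields by the trace. We write
$\sL_\psi$ for the Artin-Schreier sheaf and, if $p\neq2$,
$\sK_{\chi_2}$ for the Kummer sheaf of order $2$. Put
$$\sE_{c,\sigma}=\sL_\psi(c\lambda)\otimes
\sK_{\chi_2}(\lambda)^{\otimes\sigma},$$
where $\sigma\in\{0,1\}$, and $\sigma=0$ if $p=2$. Over an
algebraically closed field containing $c$, this sheaf on $\Gm$
determines $c$ and $\sigma$.

Let $P\in\Fq[t]$ be monic and irreducible, let $|P|=q^{\deg P}$, and
let $\theta$ be the class of $t$ in $\mathbb F_P=\Fq[t]/(P)$. The
analogue of $e^{2\pi ia/p}$ is the number $e(a/P)$ obtained by applying
$\psi$ to the coefficient of $t^{-1}$ in $a/P\in\Fq((1/t))$. The
residue theorem gives
$$e(a/P)=\psi\big(a(\theta)/P'(\theta)\big).$$
Let $X$ be an affine scheme of finite type over $\Fq[t]$, let $f$ be a
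function on $X$, and let $\pi:X\times\Gm\to\A^1\times\Gm$ be the
projection. Set $\sG^i=R^i\pi_!\sL_\psi(\lambda f)$. Then
$$\sum_{x\in X(\mathbb F_P)}e(f(x)/P)
=\sum_i(-1)^i\Tr(\Frob_{\xi_P},\sG^i),
\qquad \xi_P=\big(\theta,1/P'(\theta)\big).$$
So the horizontal problem asks for the distribution of Frobenius at the
closed points $\xi_P$ of the $(t,\lambda)$-plane. There is one such
point above each closed point of the $t$-line. They do not lie on a
curve, so Deligne's equidistribution theorem does not apply to them.

\medskip
Let $D\in\Fq[t,\lambda]$ be a polynomial not divisible by $\lambda$,
and let
$$S=\{(t,\lambda)\mid \lambda D(t,\lambda)\ne0\}.$$
Let $\cP_n$ be the set of monic irreducible $P$ of degree $n$ with
$\xi_P\in S$. For a lisse $\Ql$-sheaf $\sW$ on $S$, let
$\sW_{\rm gen}$ be its restriction to the geometric generic fiber of
$t:S\to\A^1$. We say that $\sW$ is \emph{tame at $\lambda=0$} if
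$\sW_{\rm gen}$ is tame at $0$. We say that an irreducible $\sW$ is
\emph{degenerate} if $\sW_{\rm gen}$ has a constituent
$\sE_{c,\sigma}$ with $c\in\Fqb(t)$.

Let $d\geq1$. We say that $\sW$ has \emph{type $(N,r,d)$} and
\emph{height at most $h$} if there are polynomials
$g_1,\ldots,g_r,F\in\Fq[t,\lambda,x_1,\ldots,x_N]$ with the following
properties.

(a) The polynomials $D,g_1,\ldots,g_r,F$ have degree at most $d$ in
$(\lambda,x)$ and degree at most $h$ in $t$.

(b) Let $\pi$ be the projection to $S$ of the subscheme
$g_1=\cdots=g_r=0$ of $\A^N_S$. The sheaves $R^i\pi_!\sL_\psi(F)$ are
lisse, and over $\Fqb$ the sheaf $\sW$ is a subquotient of one of them.

Our main result is the following.

\begin{theorem}\label{main}
There is a constant $C_0$ depending only on $N,r,d$ with the following
property. Let $\sW$ be an irreducible lisse sheaf on $S$, pure of
weight $0$, of type $(N,r,d)$ and of height at most $h$. Suppose that
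$\sW$ is tame at $\lambda=0$ and is not degenerate. Then for all
$n\ge1$,
$$\Big|\sum_{P\in\cP_n}\Tr(\Frob_{\xi_P},\sW)\Big|
\le C_0^{\,n+h}\,q^{(31n+7)/32}.$$
At most $C_0^{\,n+h}q^{(n+1)/2}$ monic irreducible polynomials of
degree $n$ lie outside $\cP_n$. In particular, if $q\ge C_0^{64}$ is
fixed and $n\to\infty$, the sum is $O(q^{63n/64})$, while
$\#\cP_n\sim q^n/n$.
\end{theorem}

The lower bound on $q$ depends neither on $p$ nor on the height.
Degenerate sheaves have to be excluded. Indeed, let $c\in\Fq(t)$. For
$\deg P$ large, the trace of $\sL_\psi(c\lambda)$ at $\xi_P$ depends
only on $P$ modulo the denominator of $c$, by the residue theorem. The
trace of $\sK_{\chi_2}(\lambda)$ at $\xi_P$ depends only on $\deg P$,
by Stickelberger's theorem on discriminants. Note that
$\sE_{c,\sigma}$ is the contribution of one nondegenerate critical
point, with critical value $c$, to the stationary phase formula. So
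the exceptions are the sheaves for which this formula is exact and the
critical value is rational.

In large characteristic, every exponential sum satisfies our conditions
on the type and on the ramification.

\begin{proposition}\label{tame}
There is a constant $p_0$ depending only on $N,r,d,\ell$ with the
following property. Let $X\subset\A^N_{\Fq[t]}$ be defined by $r$
equations, and suppose that these equations and $f$ have degree less
than $d$ in $x$. If $p\ge p_0$, there is a nonzero $D\in\Fq[t]$ such
that all the $\sG^i$ are lisse on $S$, tame at $\lambda=0$, and of type
$(N,r,d)$.
\end{proposition}

Now let $\sV$ be a semisimple lisse sheaf on $S$ of rank $\nu$, pure of
weight $0$. Let $G$ be its arithmetic monodromy group, let
$G_{\rm gen}$ be the monodromy group of $\sV_{\rm gen}$, and let
$K\subset \mathrm U(\nu)$ be a maximal compact subgroup of
$G(\mathbb C)$. The semisimple part of $\Frob_{\xi_P}$ defines a
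conjugacy class $\Theta_P$ in $K$. Let $G^\flat$ be the common kernel
of the irreducible representations of $G$ which give degenerate
sheaves. It is a normal subgroup containing the identity component of
$G_{\rm gen}$. For a class function $\varphi$, put
$$\varphi^\flat(g)=\int_{K\cap G^\flat}\varphi(gu)\,\mathrm du,$$
where $\mathrm du$ is the Haar probability measure. If $G=G_{\rm gen}$
is connected, $\varphi^\flat$ is the constant $\int_K\varphi$.

\begin{theorem}\label{ST}
Let $\varphi$ be a continuous class function on $\mathrm U(\nu)$ and
let $\varepsilon>0$. There is a constant $q_0$ depending only on
$N,r,d,\varphi,\varepsilon$ with the following property. If $q\ge q_0$,
if $\sV$ is tame at $\lambda=0$, and if $\sV$ and $\sV^\vee$ have type
$(N,r,d)$, then
$$\limsup_{n\to\infty}\Big|\frac1{\#\cP_n}\sum_{P\in\cP_n}
\big(\varphi(\Theta_P)-\varphi^\flat(\Theta_P)\big)\Big|
\le\varepsilon.$$
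If $\varphi$ is a linear combination of characters, one may take
$\varepsilon=0$, and the average is $O(nq^{-n/64})$.
\end{theorem}

Here $q$ stays fixed while $\deg P\to\infty$. However, $q_0$ depends on
$\varphi$, so we fall short of the full Sato-Tate law over a single
field $\Fq$. For finite groups there are only finitely many test
functions, and the result is exact.

\begin{corollary}\label{cheb}
Let $\pi:Y\to S$ be a finite \'etale Galois covering whose group
$\Gamma$ has no quotient of order $2$ or $p$. Suppose that the
geometric generic fiber of $Y\to\A^1$ is connected, and that
$\pi_*\Ql$ is tame at $\lambda=0$ and has type $(N,r,d)$. If
$q\ge C_0^{64}$, the classes $\Frob_{\xi_P}$ $(P\in\cP_n)$ become
equidistributed in $\Gamma$ as $n\to\infty$.
\end{corollary}

These results come from a vanishing theorem. For distinct
$\theta_1,\ldots,\theta_n$, put
$$A(t)=\prod_i(t-\theta_i),\qquad \lambda_i=1/A'(\theta_i).$$
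Let $\tilde U_n\subset\A^n$ be the affine open set where the $\theta_i$
are distinct and all the points $(\theta_i,\lambda_i)$ lie in $S$. On
it we have the lisse sheaf
$\tilde\sW_n=\bigotimes_i\sW(\theta_i,\lambda_i)$, where
$\sW(\theta_i,\lambda_i)$ denotes the inverse image of $\sW$ by
$(\theta_i,\lambda_i)$.

\begin{theorem}\label{vanish}
Let $\sW$ be an irreducible lisse sheaf on $S$ which is tame at
$\lambda=0$ and is not degenerate. Then
$$H^i_c(\tilde U_n\otimes\Fqb,\tilde\sW_n)=0
\quad\hbox{for } i>(31n+7)/16.$$
\end{theorem}

The sheaf $\tilde\sW_n$ is in general wildly ramified, and each of its
factors depends on all the variables. We use a Lefschetz theorem to
move to the locus where one point is at infinity and many triples of
points collide. Near this locus $\tilde\sW_n$ is essentially a smooth
inverse image of an exterior tensor product. Each colliding triple sees
the global monodromy of $\sW_{\rm gen}$, and this removes one degree of
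cohomology.

\medskip
We give two applications. In both, the sums run over all monic
irreducible $P$ of degree $n$. The first needs no information about
monodromy groups. A \emph{Deligne polynomial} is a polynomial of degree
prime to $p$ whose leading form defines a smooth projective
hypersurface.

\begin{proposition}\label{deligne}
Let $f\in\Fq[t][x_1,\ldots,x_N]$ be a Deligne polynomial of degree $d$
over $\Fq(t)$, none of whose critical values lies in $\Fqb(t)$. If $p$
is sufficiently large in terms of $N$ and $d$, then
$$\sum_{\deg P=n}|P|^{-N/2}\sum_{x\in\mathbb F_P^N}e(f(x)/P)
=O(q^{63n/64}).$$
\end{proposition}

\begin{proposition}\label{moments}
Define $T(P)$ and $K_0$ in one of the following ways.

(i) Let $a>b\ge0$, let $\alpha\in\Fq[t]$ be nonzero, and let
$\omega_1,\ldots,\omega_a$ and $\rho_1,\ldots,\rho_b$ be disjoint
families of characters of $\Fq^*$ of order dividing $m$, extended to
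$\mathbb F_P^*$ by the norm. Suppose that the identity component of the
geometric monodromy group of the corresponding hypergeometric sheaf is
$\mathrm{SL}_a$ or $\mathrm{Sp}_a$. Let $K_0$ be its compact form, and
put
$$T(P)=|P|^{-\frac{a+b-1}2}
\sum_{\substack{x_i,y_j\in\mathbb F_P^*\\ \prod x_i=\alpha\prod y_j}}
e\Big(\frac{\sum x_i-\sum y_j}{P}\Big)
\prod_i\omega_i(x_i)\prod_j\rho_j(y_j)^{-1}.$$

(ii) Let $f\in\Fq[t][x]$ have degree $d\ge3$ in $x$. Suppose that it
has $d-1$ distinct critical values $v_i$, and that the differences
$v_i-v_j$ $(i\ne j)$ are distinct. Let $K_0=\mathrm{SU}(d-1)$ and
$T(P)=|P|^{-1/2}\sum_{x\in\mathbb F_P}e(f(x)/P)$.

Let $k\ge1$. If $p$ is sufficiently large in terms of $(a,m)$,
respectively $d$, and $q$ is sufficiently large in terms of these
numbers and $k$, then
$$\frac n{q^n}\sum_{\deg P=n}|T(P)|^{2k}
=\int_{K_0}|\Tr(g)|^{2k}\,\mathrm dg+O(nq^{-n/64}).$$
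\end{proposition}

The closest earlier work is that of Ma \cite{M}. He proves homological
vanishing on configuration spaces for local systems coming from braided
vector spaces, and applies it to Gauss sums at primes of $\Fq[t]$. For
such sums see also \cite{DFL}. Gauss sums correspond to the case of
Theorem \ref{main} where $\sW$ is a Kummer sheaf in $\lambda$. Chai and
Li \cite{CL}, and Fu, Lau, Li and Xi \cite{FLLX}, prove Sato-Tate laws
for Kloosterman sums over function fields formed with the character
$\psi\circ\Tr$ of $\mathbb F_P$. That problem concerns the points
$(\theta,1)$, which do lie on a curve. Over $\mathbb Z$, results for
sums with large monodromy are available when the modulus is allowed to
be composite (\cite{FM}, \cite{KS}). The plan of combining a vanishing
range with an exponential bound for Betti numbers follows Sawin
\cite{S} and Sawin and Shusterman \cite{SS}. The detection of primes by
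exterior powers of the standard representation is taken from \cite{S}.

\medskip
Section 1 contains the local calculation, the Lefschetz theorem and the
bound for Betti numbers. The general results stated above are proved in
\S2, and the two applications in \S3.

\section{Key lemmas}

In this section $k$ is an algebraically closed field containing $\Fq$.
The central statement is Lemma \ref{local}. We begin by explaining why
the sheaves $\sE_{c,\sigma}$ are special. For $z=(z_1,z_2,z_3)$, put
$\Delta_i(z)=\prod_{j\ne i}(z_i-z_j)$.

\begin{lemma}\label{three}
Let $\sV_1,\sV_2,\sV_3$ be irreducible lisse sheaves on a dense open
subset of ${\mathbb G}_{m,k}$. Suppose that
$\bigotimes_i\sV_i(1/\Delta_i(z))$ has a nonzero section on a dense
open subset of $\A^3_k$. Then the three sheaves are isomorphic to one
and the same $\sE_{c,\sigma}$.
\end{lemma}

\begin{proof}
Put $w_1=z_2-z_3$, $w_2=z_3-z_1$, $w_3=z_1-z_2$, $w=w_1w_2w_3$ and
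$\lambda_i=1/\Delta_i$. Then $\lambda_i=-w_i/w$, so that
$$\lambda_1+\lambda_2+\lambda_3=0,\qquad
w^2\lambda_1\lambda_2\lambda_3=-1,\qquad
k(z_1,z_2,z_3)=k(\lambda_1,\lambda_2,w)(z_1).$$
Adjoining the transcendental element $z_1$ does not change invariants.
Adjoining $w$ is purely inseparable if $p=2$. If $p\ne2$, it is the
quadratic extension corresponding to
$\bigotimes_i\sK_{\chi_2}(\lambda_i)$. After twisting all the $\sV_i$
by the same power of $\sK_{\chi_2}$, we therefore have a nonzero
morphism
$$\sV_1(\lambda_1)\otimes\sV_2(\lambda_2)\to
\sV_3^\vee(-\lambda_1-\lambda_2)$$
of lisse sheaves on a dense open subset of the plane. Restricting it to
the line $\lambda_2=\mu$, we see that $\sV_1(\lambda)$ is generically
isomorphic to $\sV_3^\vee(-\lambda-\mu)$ for all but finitely many
$\mu\in k$. Every element of $k$ is a difference of two such $\mu$. So
the simple perverse sheaf on $\A^1$ extending $\sV_1[1]$ is isomorphic
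to all its translates.

Its Fourier transform $\mathscr N$ is simple and satisfies
$\mathscr N\cong\mathscr N\otimes\sL_\psi(ay)$ for all $a\in k$. If
$\mathscr N$ had positive generic rank, its sheaf of endomorphisms on
an open set would contain infinitely many nonisomorphic sheaves of rank
$1$, which is impossible. So $\mathscr N$ is punctual, and
$\sV_1\cong\sL_\psi(c_1\lambda)$. By symmetry,
$\sV_i\cong\sL_\psi(c_i\lambda)$ for each $i$. Finally,
$\sL_\psi((c_1-c_3)\lambda_1+(c_2-c_3)\lambda_2)$ is constant, so
$c_1=c_2=c_3$.
\end{proof}

We recall some facts about nearby cycles. Let $T$ be the strict
henselization of $\mathrm{Spec}\,k[b]$ at $0$, with geometric generic
point $\bar\eta$. Let $Y$ be a scheme of finite type over $k[b]$, let
$y$ be a closed point with $b(y)=0$, and let $\sG$ be a lisse sheaf on
an open subset $j:Y^\circ\hookrightarrow Y$ on which $b$ is invertible.
The Milnor fiber at $y$ is $Y_{(y)}\times_T\bar\eta$, where $Y_{(y)}$
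is the strict henselization. Put
$$\Psi_y(\sG)=
R\Gamma\big((Y_{(y)}\times_T\bar\eta)\times_YY^\circ,\sG\big).$$
This is the stalk at $y$ of the nearby cycles of $Rj_*\sG$. It has the
following properties.

(N1) It lies in degrees $\ge0$. If it lies in degrees $\ge s$, so does
$(Rj_*\sG)_y$, by the Hochschild-Serre spectral sequence.

(N2) It is unchanged by smooth inverse image and by finite extension of
$T$ (\cite{SGA} Th. finitude 3.7).

(N3) For an exterior tensor product on a fiber product over $k[b]$, it
is the tensor product of the complexes attached to the factors. This
combines the K\"unneth formula for $Rj_*$ over a field (\cite{BBD}
4.2.7) with Gabber's K\"unneth formula for nearby cycles (\cite{I}
4.7).

\medskip
We shall need to replace the $t$-line by a covering. Let $C$ be a
smooth projective curve over $k$, not necessarily connected, and let
$t:C\to\PP^1$ be finite and generically \'etale. Let $\sF$ be a lisse
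sheaf on $S_C=S\times_{\PP^1}C$ which is tamely ramified along
$\lambda=0$. Write $\sF_a$ for its restriction to the fiber over
$a\in C$. For $x\in C^n$ put $\theta_i=t(x_i)$. Let
$j:\tilde U_{n,C}\hookrightarrow C^n$ be the inverse image of
$\tilde U_n$, and let
$$\tilde\sF_n=\bigotimes_i\sF(x_i,\lambda_i).$$

Call $\beta\in k$ \emph{ordinary} if $C$ is \'etale over $\beta$ and
$D(\beta,0)\ne0$. Let $Y$ be the space of $(x_1,x_2,x_3,Q)$, where the
$x_i\in C$ lie over $\A^1$ and $Q$ is a polynomial of degree $\le2$.
Consider the sheaf
\begin{equation}\label{triple}
\sG=\bigotimes_{i=1}^3
\sF\Big(x_i,\frac b{\Delta_i(\theta)Q(\theta_i)}\Big)
\end{equation}
on the open subset of $Y\times\mathrm{Spec}\,k[b]$ where the three
arguments are defined and lie in $S_C$. Let $a_1,a_2,a_3$ be points of
$C$, not necessarily distinct, over the same ordinary $\beta$. We call
this triple \emph{nonresonant} if $H^0\Psi_y(\sG)=0$ at every point
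$y=(a_1,a_2,a_3,Q,0)$ with $Q(\beta)\ne0$.

\begin{lemma}\label{cluster}
The triple $(a_1,a_2,a_3)$ is nonresonant unless
$\sF_{a_1},\sF_{a_2},\sF_{a_3}$ have a common constituent of the form
$\sE_{c,\sigma}$.
\end{lemma}

\begin{proof}
Since $Y$ is smooth, the Milnor fiber at $y$ is irreducible. So a
nonzero element of $H^0\Psi_y(\sG)$ is a section which vanishes
nowhere. Suppose there is one. Let $T'$ be the extension of $T$ given
by $b=Q(\beta)\tau^2$. On $\A^3\times T'$ put
$\theta_i=\beta+\tau z_i$, and keep $Q$ fixed. On an \'etale
neighborhood of the special fiber, $\theta_i$ lifts to a morphism $x_i$
to $C$ which equals $a_i$ on the special fiber. We have
$$\frac b{\Delta_i(\theta)Q(\theta_i)}
=\frac{Q(\beta)}{\Delta_i(z)\,Q(\beta+\tau z_i)}.$$
Let $Z$ be the open part of this neighborhood where the right-hand
sides are defined and, together with the $x_i$, give points of $S_C$.
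It is smooth over $T'$, and its special fiber $Z_0$ is dense in
$\A^3$. The inverse image of $\sG$ extends to a lisse sheaf $\sG'$ on
$Z$, and
$$\sG'|_{Z_0}=\bigotimes_i\sF_{a_i}(1/\Delta_i(z)).$$
The morphism $Z\to Y\times T$ contracts $Z_0$ to $y$. By functoriality
of nearby cycles, our section gives a nonzero global section of
$R^0\Psi(\sG')=\sG'|_{Z_0}$. Hence there are constituents $\sV_i$ of
$\sF_{a_i}$ such that $\bigotimes_i\sV_i(1/\Delta_i)$ has a nonzero
section. Now apply Lemma \ref{three}.
\end{proof}

\begin{lemma}\label{local}
Let $a=(a_1,\ldots,a_n)\in C^n(k)$ satisfy the following conditions.

(i) Some coordinate of $a$ lies over $\infty$.

(ii) There are $s$ ordinary points over each of which lie exactly three
coordinates of $a$, forming a nonresonant triple.

(iii) There are at least $n/2$ ordinary points over each of which lies
exactly one coordinate of $a$.

\noindent Then $(R^ij_*\tilde\sF_n)_a=0$ for $i<s$.
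\end{lemma}

\begin{proof}
Let $I_1,\ldots,I_s$ be the triples of indices in (ii), let $J$ be the
set of indices in (iii), and let $I_0$ consist of the remaining
indices. We work in a neighborhood of $a$. Put $l_i=1-t/\theta_i$ if
$t(a_i)=\infty$, and $l_i=t-\theta_i$ otherwise. Put
$$B=\prod_il_i,\qquad b=\prod_{t(a_i)=\infty}(-1/\theta_i).$$
These are regular near $a$, and $b(a)=0$ by (i). On $\tilde U_{n,C}$ we
have $B=bA$, and hence $\lambda_i=b/B'(\theta_i)$. By (N1), it suffices
to show that $\Psi_a(\tilde\sF_n)$ lies in degrees $\ge s$.

First let $i\in J$. Then $\lambda_i$ is $b$ times a unit. Since
$D(t(a_i),0)\ne0$, the sheaf $\sF$ is lisse on the complement of
$\lambda=0$ in the strict henselization of $C\times\A^1$ at $(a_i,0)$.
By tameness and Abhyankar's lemma (\cite{SGA1} XIII 5.3), it becomes
constant there after adjoining the roots of $\lambda$ of order prime to
$p$. On the Milnor fiber at $a$, both $b$ and the units of the strictly
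local ring have compatible systems of such roots. So the factors
$\sF(x_i,\lambda_i)$ with $i\in J$ are constant on the Milnor fiber,
and we may omit them.

To separate the other factors, put
$$\Phi=\prod_{i\in J}l_i,\qquad M_\alpha=\prod_{i\in I_\alpha}l_i,
\qquad Q_\alpha=B/M_\alpha\qquad(0\le\alpha\le s).$$
Let $Z_\alpha$ be the relative divisor
$\sum_{i\in I_\alpha}[\theta_i]$ in $\PP^1\times C^{I_\alpha}$. Near
$a$ these divisors are pairwise disjoint. For $\alpha\ge1$, the points
$x_i$ $(i\in I_\alpha)$ and the remainder of $Q_\alpha$ modulo
$M_\alpha$ define a morphism to a copy $Y_\alpha$ of $Y$. The factors
indexed by $I_\alpha$ form the inverse image of the sheaf
(\ref{triple}) on $Y_\alpha\times\mathrm{Spec}\,k[b]$.

The polynomial $Q_0$ is monic of degree $n'=\#J+3s$. Let $Y_0$ be the
vector bundle, over a neighborhood of $(a_i)_{i\in I_0}$ in $C^{I_0}$,
of sections of $\mathscr O((n'-1)\infty)$ on $Z_0$. The points $x_i$
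$(i\in I_0)$ and the section $(Q_0-t^{n'})|_{Z_0}$ define a morphism to
$Y_0$. The function $b$ comes from $Y_0$. Where $b\ne0$, so do the
functions
$$1/\lambda_i=Q_0(\theta_i)
\prod_{i'\in I_0,\,i'\ne i}(\theta_i-\theta_{i'})\qquad(i\in I_0).$$
Thus the factors indexed by $I_0$ come from a lisse sheaf on an open
subset of $Y_0$.

We claim that the resulting morphism $\phi$ to
$Y_0\times\cdots\times Y_s$ is smooth at $a$. The map
$(x_i)_{i\in J}\mapsto\Phi$ is \'etale, so we may use the coefficients
of $\Phi$ as coordinates. When the $x_i$ with $i\notin J$ are fixed,
$\phi$ is affine-linear in $\Phi$. Its linear part is the restriction
map
$$H^0\big(\PP^1,\mathscr O((\#J-1)\infty)\big)\to
\bigoplus_\alpha H^0\big(Z_\alpha,\mathscr O((\#J-1)\infty)\big),$$
followed on $Z_\alpha$ by multiplication by
$\prod_{\alpha'\ne\alpha}M_{\alpha'}$. These multiplications are
isomorphisms. For $\alpha=0$ we use here that $M_1\cdots M_s$ is monic,
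so that it generates $\mathscr O(3s\infty)$ at $\infty$. The
restriction map is surjective because
$\sum_\alpha\deg Z_\alpha=n-\#J\le\#J$. This proves the claim.

The target of $\phi$ is the fiber product over $k[b]$ of $Y_0$ and the
schemes $Y_\alpha\times\mathrm{Spec}\,k[b]$. Near $a$, the open set
$\tilde U_{n,C}$ is the inverse image of the product of the open sets
on which the factors are defined. By (N2) and (N3),
$\Psi_a(\tilde\sF_n)$ is the tensor product of a vector space, a
complex in degrees $\ge0$ coming from $Y_0$, and $s$ complexes
$\Psi_y(\sG)$. By (ii), each of the latter lies in degrees $\ge1$.
\end{proof}

\begin{lemma}\label{lefschetz}
Let $\Sigma_1,\ldots,\Sigma_u$ be disjoint finite subsets of $C(k)$,
each meeting every component of $C$. Let $n_1,\ldots,n_u$ be positive
integers with sum $n-m$, where $m\ge0$. Let $L\subset C^n$ be the
closed set of points having at least $n_\alpha$ coordinates in
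$\Sigma_\alpha$ for each $\alpha$. Then
$$H^i(\tilde U_{n,C},\tilde\sF_n)\to H^i(L,Rj_*\tilde\sF_n)$$
is injective for $i\le m$.
\end{lemma}

\begin{proof}
Since $j$ is affine, $E=Rj_*\tilde\sF_n[n]$ is perverse. Imposing the
conditions one coordinate at a time gives a chain
$$C^n=L_0\supset L_1\supset\cdots\supset L_{n-m}=L.$$
Among finitely many functions, at least $e$ vanish if and only if their
last $e$ elementary symmetric functions vanish. So $L_v$ is locally the
zero set of $v$ functions, and $E|_{L_v}$ lies in ${}^pD^{\ge-v}$ by
\cite{BBD} 4.1.10.

On $L_v-L_{v+1}$, the number of coordinates in a certain
$\Sigma_\alpha$ has a fixed value $e$. So this set is closed in a
disjoint union of copies of $(C-\Sigma_\alpha)^{n-e}$, and it is
affine. By Artin's theorem (\cite{BBD} 4.1.2),
$H^i_c(L_v-L_{v+1},E)=0$ for $i<-v$. As $v\le n-m-1$, we get
$H^i_c(C^n-L,E)=0$ for $i\le m-n$. The lemma follows.
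\end{proof}

For the rest of this section, $k=\Fqb$. Write
$b_c(V,E)=\sum_i\dim H^i_c(V,E)$. We use the following case of
\cite{K5} Theorem 12. If $V\subset\A^M$ is defined by $M'$ equations of
degree at most $e$, and $l$ is a linear form, then
\begin{equation}\label{katz}
b_c(V,\sL_\psi(l))\le3(e+3)^{M+M'}.
\end{equation}
The next lemma transfers such bounds to subquotients. Its proof uses
generic flags in the manner of Beilinson \cite{B}.

\begin{lemma}\label{flag}
Let $U\subset\A^n$ be an affine open subset, and let
$E\in D^b_c(U,\Ql)$ have lisse cohomology sheaves. Suppose that
$b_c(U\cap\Lambda,E)\le B$ for every affine subspace $\Lambda$. Then
every lisse subquotient $\sG$ of a cohomology sheaf of $E$ satisfies
$b_c(U,\sG)\le2(n+1)B$.
\end{lemma}

\begin{proof}
We may assume that $U$ is nonempty. Put
$E^\vee=R\mathscr Hom(E,\Ql)$. Cut $U$ by a general flag of affine
subspaces, obtaining
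$U=V_n\supset\cdots\supset V_0\supset V_{-1}=\emptyset$ with
$\dim V_v=v$. Let $\mathscr M$ be one of the finitely many constituents
of the cohomology sheaves of $E^\vee$. By Deligne's weak Lefschetz
theorem (\cite{K4} 3.4.1 and the Appendix), the map
$H^i(V_v,\mathscr M)\to H^i(V_{v-1},\mathscr M)$ is bijective for
$i<v-1$ and injective for $i=v-1$. Together with Artin's theorem, this
shows that $H^i(V_v,V_{v-1};\mathscr M)=0$ for $i\ne v$.

So $\mu_v=\dim H^v(V_v,V_{v-1};-)$ is additive on sheaves with these
constituents, and the spectral sequence computing
$H^*(V_v,V_{v-1};E^\vee)$ degenerates. By Poincar\'e duality,
$$\mu_v(\sG^\vee)\le\sum_i\mu_v(\mathscr H^iE^\vee)
=\dim H^*(V_v,V_{v-1};E^\vee)\le2B.$$
Finally, $b_c(U,\sG)=\dim H^*(U,\sG^\vee)\le\sum_v\mu_v(\sG^\vee)$.
\end{proof}

Let $U_n=\tilde U_n/\mathfrak S_n$. It is an affine open subset of the
space $\A^n$ of monic polynomials $A$ of degree $n$. Permuting the
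tensor factors, we descend $\tilde\sW_n$ to a lisse sheaf $\sW_n$ on
$U_n$, defined over $\Fq$. Representations of $\mathfrak S_n$ also give
lisse sheaves on $U_n$. Let $\mathrm{perm}=1\oplus\mathrm{std}$ be the
permutation representation.

\begin{lemma}\label{betti}
There is a constant $C_1$ depending only on $N,r,d$ such that, if $\sW$
has type $(N,r,d)$ and height at most $h$, then
$b_c(U_n,\sW_n\otimes\wedge^v\mathrm{std})\le C_1^{\,n+h}$ for all $n$
and $v$.
\end{lemma}

\begin{proof}
Let $g_1,\ldots,g_r,F$ be as in the definition of the type, with $\sW$
a subquotient of $R^w\pi_!\sL_\psi(F)$. Let $X_n$ be the scheme of
tuples consisting of a monic polynomial $A$ of degree $n$ and
polynomials $\lambda,y,x_1,\ldots,x_N,u,u',R$ in $t$ of degree less
than $n$, subject to the following congruences modulo $A$:
$$\lambda A'\equiv1,\quad yD(t,\lambda)\equiv1,\quad
g_i(t,\lambda,x)\equiv0,\quad uu'\equiv1,\quad
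R\equiv A'F(t,\lambda,x).$$
Write each congruence as an equality, with an unknown quotient of
degree less than $dn+h$, and compare coefficients. This presents $X_n$
by $O(n+h)$ equations of degree at most $d+1$ in $O(n+h)$ variables,
with implied constants depending only on $N,r,d$.

Let $l$ be the coefficient of $t^{n-1}$ in $R$. It is the trace of
$F(t,\lambda,x)$ in the algebra of polynomials modulo $A$. Let
$\pi_n:X_n\to U_n$ be the projection, and put
$E=R\pi_{n!}\sL_\psi(l)$. By (\ref{katz}), we have
$b_c(U_n\cap\Lambda,E)\le C_2^{\,n+h}$ for every affine subspace
$\Lambda$, where $C_2$ depends only on $N,r,d$.

Over $\tilde U_n$, evaluation at the $\theta_i$ identifies the fibers
of $\pi_n$ with
$$\prod_i\pi^{-1}(\theta_i,\lambda_i)\times\Gm^n,$$
and identifies $l$ with the sum of the values of $F$. The group
$\mathfrak S_n$ acts by permuting the factors. By the K\"unneth
formula, $E$ has lisse cohomology sheaves. In degree $nw$, the first
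product contributes a sheaf with the subquotient
$\sW_n\otimes\mathrm{sgn}^w$. The torus contributes all the sheaves
$\wedge^v\mathrm{perm}$. Now $\wedge^v\mathrm{std}$ is a direct factor
of
$\wedge^v\mathrm{perm}\cong\mathrm{sgn}\otimes\wedge^{n-v}\mathrm{perm}$.
So, for either parity of $w$, the sheaf
$\sW_n\otimes\wedge^v\mathrm{std}$ is a subquotient of a cohomology
sheaf of $E$. Apply Lemma \ref{flag}.
\end{proof}

\section{Proof of the theorems}

\begin{proof}[Proof of Theorem \ref{vanish}]
The dual of $\sW$ satisfies the same hypotheses as $\sW$. By Poincar\'e
duality, it therefore suffices to show that for $n\ge8$ and
$m=\lfloor(n-8)/16\rfloor$, we have
\begin{equation}\label{low}
H^i(\tilde U_n\otimes k,\tilde\sW_n)=0\quad\hbox{for } i\le m.
\end{equation}
Here we may take for $k$ an algebraically closed field of transcendence
degree $1$ over $\Fq$. For each of the infinitely many
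$\beta\in k-\Fqb$, the field $k$ is an algebraic closure of
$\Fq(\beta)$. So the fiber $\sW_\beta$ is a copy of $\sW_{\rm gen}$.

The fundamental group of the geometric generic fiber has normal image
in $\pi_1(S)$. By Clifford's theorem, $\sW_{\rm gen}$ is semisimple,
and the absolute Galois group of $\Fq(t)$ permutes its isotypic
components transitively. Since $\sW$ is not degenerate, one of the
following three cases occurs. In each case we choose $(C,\sF)$ as in
\S1, defined over $\Fqb$. Every $\beta\in k-\Fqb$ is then ordinary.

(a) \emph{No constituent of $\sW_{\rm gen}$ has the form
$\sE_{c,\sigma}$.} Take $C=\PP^1$ and $\sF=\sW$. By Lemma
\ref{cluster}, $(\beta,\beta,\beta)$ is nonresonant.

(b) \emph{All constituents have the form $\sE_{c,\sigma}$, with $c$ of
separable degree greater than $1$ over $\Fqb(t)$.} The isotypic
components form a finite set on which the absolute Galois group of
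$\Fqb(t)$ acts without fixed points. Let $C\to\PP^1$ be the
corresponding covering. Each of its components has degree at least
$2$. The covering $S_C\to S$ is \'etale, since the geometric
fundamental group of $S$ acts on this finite set. Geometrically, $\sW$
is the direct image of the sheaf $\sF$ on $S_C$ given by the
tautological isotypic component. Hence
$$H^i(\tilde U_n\otimes k,\tilde\sW_n)
=H^i(\tilde U_{n,C},\tilde\sF_n).$$
Distinct points $a$ over $\beta$ give distinct isotypic components
$\sF_a$ of $\sW_\beta$. By Lemma \ref{cluster}, a triple over $\beta$
is nonresonant whenever its points are not all equal.

(c) \emph{All constituents have the form $\sE_{c,\sigma}$, with
$c\notin\Fqb(t)$ purely inseparable over $\Fqb(t)$.} Take $C=\PP^1$ and
$\sF=\sW$. We show that $(\beta,\beta,\beta)$ is nonresonant. Let
$e>1$ be the least power of $p$ with $g=c^e\in\Fqb(t)$. Then $g'\ne0$
and $\sL_\psi(c\lambda)\cong\sL_\psi(g\lambda^e)$. So over a dense open
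subset of $\A^1_{\Fqb}$, the sheaf $\sW$ is a direct sum of sheaves
$$\mathscr M(t)\otimes\sL_\psi(g(t)\lambda^e)\otimes
\sK_{\chi_2}(\lambda)^{\otimes\sigma}$$
with $\mathscr M$ lisse. The sheaf (\ref{triple}) decomposes
accordingly. By the proof of Lemma \ref{cluster}, only summands
involving the same $g$ three times can have a nonzero section. Put
$u(t)=(t-\theta_3)Q(t)$. Such a summand is the tensor product of a
sheaf which is tame along $\theta_1=\theta_2$ with the Artin-Schreier
sheaf of
$$b^e\,\frac{(g/u^e)(\theta_1)-(g/u^e)(\theta_2)}
{(\theta_1-\theta_2)^e}.$$
Since $(g/u^e)'=g'/u^e\ne0$, this function has a pole of order $e-1$
along $\theta_1=\theta_2$, and $e-1$ is prime to $p$. The summand is
thus totally wild along this divisor. The divisor meets the Milnor
fiber, so the summand has no nonzero section.

\medskip
Now choose distinct elements
$$\beta_1,\ldots,\beta_{2m+1},\quad\gamma_1,\ldots,\gamma_{n-7m-4}$$
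of $k-\Fqb$. Let $L\subset C^n$ be defined by the following conditions.
At least one coordinate lies over $\infty$, and at least one lies over
each $\gamma_\alpha$. In cases (a) and (c), at least three coordinates
are equal to each $\beta_\alpha$. In case (b), we choose two disjoint
subsets of $t^{-1}(\beta_\alpha)$, each meeting every component of $C$,
and we require at least two coordinates in the first and at least one
in the second. The number of coordinates prescribed is
$$1+(n-7m-4)+3(2m+1)=n-m,$$
so Lemma \ref{lefschetz} applies to $L$.

Let $a\in L(k)$. Its remaining $m$ coordinates lie over at most $m$ of
the chosen points. So over at least $m+1$ of the $\beta_\alpha$ there
are exactly three coordinates, and these form a nonresonant triple.
Over at least $n-8m-4$ of the $\gamma_\alpha$ there is exactly one
coordinate, and $n-8m-4\ge n/2$ by the choice of $m$. By Lemma
\ref{local}, $R^ij_*\tilde\sF_n$ vanishes on $L$ for $i\le m$. Hence
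$H^i(L,Rj_*\tilde\sF_n)=0$ for $i\le m$, and Lemma \ref{lefschetz}
gives (\ref{low}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For $g\in\mathfrak S_n$, the number
$$\det(1-g,\mathrm{std})
=\sum_{v=0}^{n-1}(-1)^v\Tr(g,\wedge^v\mathrm{std})$$
is $n$ if $g$ is an $n$-cycle, and $0$ otherwise. The points
$A\in U_n(\Fq)$ whose Frobenius is an $n$-cycle are the elements $P$ of
$\cP_n$. At such a point, Frobenius permutes the tensor factors of
$\sW_n$ cyclically. Its trace is then the trace of its $n$-th power on
one factor, namely $\Tr(\Frob_{\xi_P},\sW)$. Therefore
\begin{equation}\label{hooks}
n\sum_{P\in\cP_n}\Tr(\Frob_{\xi_P},\sW)
=\sum_{v=0}^{n-1}(-1)^v\sum_{A\in U_n(\Fq)}
\Tr(\Frob_A,\sW_n\otimes\wedge^v\mathrm{std}).
\end{equation}
Over $\Fqb$ we have
$$H^i_c(U_n,\sW_n\otimes\wedge^v\mathrm{std})=
\big(H^i_c(\tilde U_n,\tilde\sW_n)\otimes
\wedge^v\mathrm{std}\big)^{\mathfrak S_n}.$$
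This group vanishes for $i>(31n+7)/16$ by Theorem \ref{vanish}, and it
has weights at most $i$ by \cite{D2} 3.3.4 and 3.3.10. By the trace
formula and Lemma \ref{betti}, each inner sum on the right of
(\ref{hooks}) has absolute value at most $C_1^{\,n+h}q^{(31n+7)/32}$.
This proves the first assertion.

The excluded primes lie on the variety $V$ of squarefree monic $A$ such
that $D(t,1/A')\equiv0$ modulo $A$. Put $n_0=\lfloor n/2\rfloor$. On
the space of $n$ distinct ordered points, the morphism
$(\theta_i,A'(\theta_i))_{i\le n_0}$ is smooth, because a monic
polynomial of degree $n-n_0$ can take arbitrary values at $n_0$
distinct points. So the equations $D(\theta_i,\lambda_i)=0$
$(i\le n_0)$ define a subset of codimension at least $n_0$, and
$\dim V\le(n+1)/2$. As in Lemma \ref{betti}, $V$ is defined by $O(n+h)$
equations of degree at most $d+1$ in $O(n+h)$ variables. The bound
(\ref{katz}) with $l=0$ and the trace formula give the second
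assertion.
\end{proof}

\begin{remark}
The term $v=0$ of (\ref{hooks}) is a sum over squarefree moduli of a
twisted-multiplicative function, and we have shown that it satisfies
the same bound. Over $\mathbb Z$, Kowalski and Soundararajan (\cite{KS}
\S1.4) ask for general conditions ensuring a power saving in such sums.
\end{remark}

\begin{proof}[Proof of Proposition \ref{tame}]
Work over an algebraic closure of $\Fq(t)$. By \cite{K5} Theorem 1, the
generic ranks of the sheaves $R^if_!\mathbb Q_\ell$ on $\A^1$ are at
most a constant $B$ depending only on $N,r,d$. If $p>\ell^B$, then $p$
does not divide the order of $\mathrm{GL}_B(\mathbb F_\ell)$. So
$\mathrm{GL}_B(\mathbb Z_\ell)$ has no nontrivial pro-$p$ subgroup, and
these sheaves are everywhere tame.

The Fourier transform of a tame perverse sheaf on $\A^1$ is lisse on
$\Gm$ and tame at $0$ (\cite{L} 2.3.1.3, 2.3.2 and 2.5.3.1). Up to a
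shift, the restrictions of the $\sG^i$ to the geometric generic fiber
are the cohomology sheaves of the Fourier transform of $Rf_!\Ql$. So
they are lisse on $\Gm$ and tame at $0$. The closed set where some
$\sG^i$ is not lisse therefore has finite image in the $t$-line. Take
for $D$ a nonzero polynomial vanishing on this image.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ST}]
We have $\sup|\varphi^\flat|\le\sup|\varphi|$. By the Peter-Weyl
theorem, it suffices to prove the last assertion when $\varphi$ is an
irreducible character of $\mathrm U(\nu)$. The restriction of $\varphi$
to $K$ is a sum of characters $\chi_\sW$ of irreducible representations
of $G$. The corresponding sheaves $\sW$ are direct factors of
$\sV^{\otimes a}\otimes(\sV^\vee)^{\otimes b}$, with $a,b$ depending
only on $\varphi$. They are pure of weight $0$ and tame at
$\lambda=0$. By the K\"unneth formula, they have type
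$((a+b)N,(a+b)r,d)$.

Direct sums of degenerate representations are stable under tensor
products, duals and subquotients. So they are exactly the
representations of $G/G^\flat$. If $\sW$ is degenerate, then
$\chi_\sW^\flat=\chi_\sW$. Otherwise the normal subgroup $G^\flat$ has
no nonzero invariant vector in this representation. Since
$K\cap G^\flat$ is Zariski dense in $G^\flat$, we then have
$\chi_\sW^\flat=0$. Thus $\varphi-\varphi^\flat$ is a sum of characters
of nondegenerate sheaves, and Theorem \ref{main} applies to each of
them.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cheb}]
A nontrivial irreducible representation of $\Gamma$ gives a direct
factor $\sW$ of $\pi_*\Ql$, and $\sW_{\rm gen}$ is irreducible with the
same monodromy group. If $\sW$ were degenerate, $\Gamma$ would have a
nontrivial character of order dividing $2p$. This is excluded, so
Theorem \ref{main} applies to every nontrivial irreducible character
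of $\Gamma$.
\end{proof}

\section{Deligne polynomials and hypergeometric sums}

In this section $p$ is large enough for Proposition \ref{tame} to
apply. So $D$ depends only on $t$, and $\cP_n$ contains all monic
irreducible polynomials of degree $n$ when $n$ is large. We are free to
multiply $D$ by a nonzero polynomial in $t$, since this changes only
the height.

\begin{proof}[Proof of Proposition \ref{deligne}]
We may assume that $f$ remains a Deligne polynomial of degree $d$
wherever $D(t)\ne0$. By \cite{D1} 8.4-8.5, on $S$ we have $\sG^i=0$ for
$i\ne N$, and $\sG^N$ is pure of weight $N$. By Theorem \ref{main}, it
suffices to show that no constituent of $\sG^N$ is degenerate.

Work over an algebraic closure of $\Fq(t)$. Away from the critical
values, the projective closures of the fibers of $f$ form a smooth
proper family, with a smooth relative divisor at infinity. So
$Rf_!\Ql$ has lisse cohomology sheaves there. Suppose that
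$\sE_{c,\sigma}$ is a constituent of $\sG^N_{\rm gen}$. By Fourier
inversion, $Rf_!\Ql$ has a perverse constituent which is either the
punctual sheaf at $c$ or the extension of $\sK_{\chi_2}(y-c)[1]$.
Neither is lisse at $c$. So $c$ is a critical value, and
$c\notin\Fqb(t)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{moments}]
In case (i), let $\mathscr H$ be the hypergeometric sheaf on $\Gm$
attached to the $\omega_i$ and the $\rho_j$. It is geometrically
irreducible of rank $a$ and pure of weight $a+b-1$. Its dual is
geometrically obtained by inverting $\psi$ and all the characters
(\cite{K3} 8.4.2; for the local monodromy, see also \cite{Fu}
Proposition 0.7). Assume that $\alpha$ divides $D$. Rescaling the
variables by $\lambda$ shows that $T(P)$ is, up to sign, the trace at
$\xi_P$ of
$$\sV=\sK_\omega(\lambda)\otimes
\mathscr H\big(\alpha(t)\lambda^{a-b}\big)
\Big(\frac{a+b-1}2\Big),\qquad
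\omega=\prod_i\omega_i^{-1}\prod_j\rho_j,$$
where $\sK_\omega$ is the Kummer sheaf of $\omega$. We may assume that
$m$ divides $q-1$. Then $\sV$ is geometrically a direct factor of the
sheaf $\sG^{a+b-1}$ attached to
$$X=\Big\{(u,v)\in\Gm^{a+b}\ \Big|\ \prod u_i^m=\alpha\prod v_j^m\Big\},
\qquad f=\sum u_i^m-\sum v_j^m.$$
The same holds for $\sV^\vee$ with $-f$ in place of $f$. So both
sheaves are tame at $\lambda=0$, and their type is bounded in terms of
$a$ and $m$. The map $\lambda\mapsto\alpha\lambda^{a-b}$ is finite on
the generic fiber, and $\sK_\omega$ has finite order. Hence the
identity component $G_0$ of $G_{\rm gen}$ is that of the geometric
monodromy group of $\mathscr H$.

In case (ii), take $X=\A^1_{\Fq[t]}$ and $\sV=\sG^1(1/2)$, where $D$ is
divisible by the leading coefficient of $f$. This sheaf has rank $d-1$
and is pure of weight $0$. Its dual is obtained by replacing $f$ by
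$-f$. For all but finitely many $\beta\in\Fqb$, the critical values of
$f(\beta,x)$ satisfy the hypothesis in (ii). A theorem of Katz
(\cite{K3} 7.9-7.10; see also \cite{KS} \S6) says that, for $p$ large
in terms of $d$, the monodromy group of $\sV_\beta$ then contains
$G_0=\mathrm{SL}_{d-1}$. A representation of $G/G_{\rm gen}$ gives a
sheaf coming from the $t$-line, and such a sheaf is constant on every
geometric fiber. So $G_{\rm gen}$ contains the monodromy group of
$\sV_\beta$, and hence contains $G_0$.

In both cases $\sV$ is irreducible, $G_0\subset G^\flat$, and $G$
normalizes $G_0$. As $G_0$ is a special linear or symplectic group in
its standard representation, $G$ is contained in the product of $G_0$
and the scalars. The function $\varphi=|\Tr|^{2k}$ is a character of
the unitary group and is invariant under multiplication by unitary
scalars. So $\varphi^\flat$ is the constant
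$\int_{K_0}|\Tr(g)|^{2k}\,\mathrm dg$, and the proposition follows from
Theorem \ref{ST}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{B} A. Beilinson, \emph{On the derived category of perverse
sheaves}, in Lecture Notes in Math. 1289, Springer (1987), 27--41.

\bibitem{BBD} A. Beilinson, J. Bernstein and P. Deligne,
\emph{Faisceaux pervers}, Ast\'erisque 100 (1982).

\bibitem{CL} C.-L. Chai and W.-C. W. Li, \emph{Character sums,
automorphic forms, equidistribution, and Ramanujan graphs I}, Forum
Math. 15 (2003), 679--699.

\bibitem{DFL} C. David, A. Florea and M. Lal\'in, \emph{Nonvanishing of
$L$-functions associated to fixed order characters over function
fields}, arXiv:2506.07815.

\bibitem{D1} P. Deligne, \emph{La conjecture de Weil I}, Publ. Math.
IH\'ES 43 (1974), 273--307.

\bibitem{D2} P. Deligne, \emph{La conjecture de Weil II}, Publ. Math.
IH\'ES 52 (1980), 137--252.

\bibitem{SGA} P. Deligne, \emph{Cohomologie \'etale} (SGA
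$4\frac12$), Lecture Notes in Math. 569, Springer (1977).

\bibitem{DFI} W. Duke, J. Friedlander and H. Iwaniec,
\emph{Equidistribution of roots of a quadratic congruence to prime
moduli}, Ann. of Math. 141 (1995), 423--441.

\bibitem{FM} \'E. Fouvry and P. Michel, \emph{Sur le changement de
signe des sommes de Kloosterman}, Ann. of Math. 165 (2007), 675--715.

\bibitem{Fu} L. Fu, \emph{Calculation of $\ell$-adic local Fourier
transformations}, Manuscripta Math. 133 (2010), 409--464.

\bibitem{FLLX} L. Fu, Y.-K. Lau, W.-C. W. Li and P. Xi,
\emph{Equidistribution of Kloosterman sums over function fields},
arXiv:2406.10106.

\bibitem{SGA1} A. Grothendieck, \emph{Rev\^etements \'etales et groupe
fondamental} (SGA 1), Lecture Notes in Math. 224, Springer (1971).

\bibitem{HP} D. R. Heath-Brown and S. J. Patterson, \emph{The
distribution of Kummer sums at prime arguments}, J. Reine Angew. Math.
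310 (1979), 111--130.

\bibitem{I} L. Illusie, \emph{Autour du th\'eor\`eme de monodromie
locale}, Ast\'erisque 223 (1994), 9--57.

\bibitem{K1} N. Katz, \emph{Sommes exponentielles}, Ast\'erisque 79
(1980).

\bibitem{K2} N. Katz, \emph{Exponential sums over finite fields and
differential equations over the complex numbers: some interactions},
Bull. Amer. Math. Soc. 23 (1990), 269--309.

\bibitem{K3} N. Katz, \emph{Exponential Sums and Differential
Equations}, Ann. of Math. Studies 124, Princeton (1990).

\bibitem{K4} N. Katz, \emph{Affine cohomological transforms,
perversity, and monodromy}, J. Amer. Math. Soc. 6 (1993), 149--222.

\bibitem{K5} N. Katz, \emph{Sums of Betti numbers in arbitrary
characteristic}, Finite Fields Appl. 7 (2001), 29--44.

\bibitem{KS} E. Kowalski and K. Soundararajan, \emph{Exponential sums,
twisted multiplicativity and moments}, arXiv:2107.06527.

\bibitem{L} G. Laumon, \emph{Transformation de Fourier, constantes
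d'\'equations fonctionnelles et conjecture de Weil}, Publ. Math.
IH\'ES 65 (1987), 131--210.

\bibitem{M} Z. Y. Ma, \emph{Optimal homological vanishing: cancellation
of character sums and Patterson's conjecture over $\Fq[t]$},
arXiv:2606.26440.

\bibitem{S} W. Sawin, \emph{Square-root cancellation for sums of
factorization functions over short intervals in function fields}, Duke
Math. J. 170 (2021), 997--1026.

\bibitem{SS} W. Sawin and M. Shusterman, \emph{Short sums of trace
functions over function fields and their applications},
arXiv:2512.24080.

\end{thebibliography}

\end{document}
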